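\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand*\dd{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
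\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[The acoustic limit of hard-sphere dynamics]
{The acoustic limit of hard-sphere dynamics\\ beyond the Boltzmann--Grad scaling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fluid equations have been obtained from the deterministic dynamics of $N$ hard
spheres in vessels whose size, in mean free paths, is at most a power of
$\log\log N$ \cite{BGSShydro,DHM2}. We remove this restriction for the acoustic
system. In dimension $d\ge3$, the equilibrium fluctuations of mass, momentum,
and energy are shown to follow the linearized Euler equations whenever the
volume fraction and the Knudsen number vanish, at unrelated rates. In
particular, the hydrodynamic limit can be taken before the low-density limit.
We also treat arbitrary initial distributions with relative entropy
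$O(\delta^2N)$, if the amplitude $\delta$ is small compared with the Knudsen
number and with a power of the volume fraction. For well-prepared data, this
yields convergence to local equilibrium in relative entropy at each time.
\end{abstract}

\maketitle

\section{Introduction}

The derivation of fluid equations from Newton's laws is a central part of
Hilbert's sixth problem, see \cite{PS,Spohn} for reviews. For a gas of hard
spheres it involves two small numbers. One is the volume fraction, which is
comparable to the ratio $\eps$ between the diameter of a sphere and the mean
free path. The other is the Knudsen number $1/L$, where $L$ is the size of the
vessel in mean free paths. The number of particles is then close to
$N=\eps^{1-d}L^d$. The hydrodynamic limit consists in letting $L\to\infty$ at
fixed $\eps$. It is open even in its linear version, namely, the conjecture that
the equilibrium fluctuations of the conserved fields solve the linearized Euler
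equations \cite[Part~I, Section~7.1]{Spohn}. What is missing is an ergodic
theorem for the dynamics.

The known way around this obstacle goes through the Boltzmann equation.
{\sc Lanford} \cite{Lanford} derived it for short times in the Boltzmann--Grad
limit, that is, for $\eps\to0$ at fixed $L$. The corresponding result for
equilibrium correlations is in \cite{BLLS}. Linear hydrodynamics was first
reached by {\sc Bodineau, Gallagher, \& Saint-Raymond} \cite{BGS} for $d=2$.
The works closest to ours are those of {\sc Bodineau, Gallagher, Saint-Raymond,
\& Simonella} \cite{BGSScorr,BGSShydro}, who justify the linearized Boltzmann
equation for all times in dimension $d\ge3$ and obtain fluctuating hydrodynamics
for $L\le\log\log\log N$. See {\sc Le Bihan} \cite{LeBihan} for another proof of
the kinetic limit. In the nonlinear case, {\sc Deng, Hani, \& Ma}
\cite{DHM1,DHM2} derive the Boltzmann equation for long times, and the
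compressible Euler equations for $L\ll(\log\log N)^{1/2}$. A central limit
theorem around regular Boltzmann solutions is given in \cite{OAI}. All of these
results stay within iterated logarithms of the Boltzmann--Grad scaling, whereas
in a gas of given density $L$ is proportional to $N^{1/d}$.

Away from that scaling, Euler equations and their linearization are available
when a conservative noise is added to the dynamics, see {\sc Olla, Varadhan, \&
Yau} \cite{OVY} and {\sc Olla \& Xu} \cite{OX}, and for the integrable system of
hard rods \cite{BW,FO}. For one-dimensional Hamiltonian systems, {\sc Doyon}
\cite{Doyon} obtains a linearized Euler equation on the abstract space of all
extensive conserved quantities.

In this note we derive the acoustic system
\begin{equation}\label{eq:acoustic}
 \partial_t\rho+\Div u=0,\qquad \partial_tu+\nabla(\rho+\theta)=0,\qquad
 \partial_t\theta+\tfrac2d\Div u=0
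\end{equation}
from deterministic hard spheres in the whole dilute range
\[
 1\ll L\ll N^{1/d},
\]
which is to say for $\eps\to0$ and $L\to\infty$ with no relation between the
two. Thus, at a small fixed density, equilibrium fluctuations obey
\eqref{eq:acoustic} in the limit $L\to\infty$, up to an error which vanishes
with the density. We moreover prove a law of large numbers for sound waves of
small amplitude $\delta$. There, no factorization or regularity of the initial
distribution is required, but only a bound on its relative entropy.

Our strategy is modeled on the work of {\sc Friedrich, Seitz, \& Stefanelli}
\cite{FSS}, who derive linear elastodynamics from a damped lattice by sending
the lattice spacing and the amplitude $\delta$ to zero at unrelated rates. They
do not follow the microscopic solution perturbatively. Instead, they propagate
an energy bound of order $\delta^2$ and pass to the limit in the microscopic
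balance of momentum. The stress is linearized on a good set of cells, and the
energy bound makes the bad cells negligible on the scale $\delta$. Convergence
of the initial energies then improves the mode of convergence. For the gas, we
replace the energy by the relative entropy, or by the variance in the case of
fluctuations, and the cells by clusters of colliding particles. These
quantities are controlled for all times, so that the length of the time interval
plays no role. At the level of the Boltzmann equation, the entropy is used in
this way by {\sc Bardos, Golse, \& Levermore} \cite{BGL}, who also assume the
amplitude to be small compared with the Knudsen number.

The new difficulty is the constitutive law. In a lattice it follows from a
Taylor expansion. In a gas it holds only after averaging in time, a property
known as the Boltzmann--Gibbs principle \cite{BR,Spohn}. It is enough to average
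over a large but fixed number of mean free times, and this is the time scale of
\cite{BGSScorr}. However, the estimates there rely on a conditioning which
removes pathological clusters from the entire vessel, and in our regime such
clusters do occur somewhere. The main step is therefore an approximation of
time-evolved observables, in variance and \emph{uniformly in the volume}, by
sums over small groups of particles. It allows us to transfer the theorem of
\cite{BGSScorr} from one fixed torus to all larger ones. The idea of truncating
an expansion in $L^2$ after each short time step comes from \cite{BGSScorr}, and
expansions in dynamical clusters are taken from
\cite{BGSScluster,LeBihan,Sinai}. We combine them with a Poincar\'e inequality,
which makes the conditioning unnecessary.

The model and the result, Theorem~\ref{thm:main}, are presented in
Section~\ref{sec:setting}. Section~\ref{sec:fluct} contains the uniform
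approximation and the proof of the statement on fluctuations. Distributions out
of equilibrium are addressed in Section~\ref{sec:noneq}. Some static estimates
are proved in the Appendix.

\section{Setting of the problem and main result}\label{sec:setting}

We first describe the particle system and then state the convergence theorem.
The dimension $d\ge3$ is fixed, and $|S|$ stands for the cardinality of a finite
set $S$. The letter $c$ denotes positive constants which do not depend on
$\eps$, $L$, and $\delta$, and whose value may change.

\subsection{Particle model}
Let $\Lambda:=(\R/L\Z)^d$ with $L\ge1$, and let $\eps>0$ be small. A
\emph{configuration} is a finite set $\omega$ of particles
$z=(x,v)\in\Lambda\times\R^d$. It is \emph{admissible} if all its positions are
at mutual distance larger than $\eps$. We write
$\la\omega,f\ra:=\sum_{z\in\omega}f(z)$. With
$M(v):=(2\pi)^{-d/2}e^{-|v|^2/2}$, we set
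\[
 \dd\nu:=\eps^{1-d}M(v)\dd x\dd v,\qquad
 \int f\dd\lambda:=\sum_{q\ge0}\frac1{q!}\int f(\{z_1,\dots,z_q\})\dd\nu^{\otimes q}.
\]
The total mass of $\nu$ is $N:=\eps^{1-d}L^d$. The \emph{Gibbs measure} $G$ is
the normalized restriction of $\lambda$ to admissible configurations. The
symbols $\E$, $\Var$, and $\Cov$ refer to $G$. In these units the mean free path
is of order one and the volume fraction is of order $\eps$.

Particles move along straight lines until two of them are at distance $\eps$. If
$\sigma$ is the unit vector joining their centers, their velocities then become
\[
 v'=v-((v-v_*)\cdot\sigma)\sigma,\qquad v_*'=v_*+((v-v_*)\cdot\sigma)\sigma .
\]
This defines a reversible flow $T_t$ on $\lambda$-almost all admissible
configurations, which preserves $\lambda$ and hence $G$
\cite{Alexander,CIP}. For $S\subset\omega$, the symbol $T_tS$ always indicates
the evolution of $S$ \emph{in the absence of the other particles}. Statements on
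configurations are meant up to $\lambda$-null sets. This is harmless, as almost
no configuration is mapped into a given null set by deleting particles and
applying $T_t$.

The definition of $\lambda$ gives
\begin{equation}\label{eq:sumint}
 \int\sum_{Y\subset S}f(Y,S\setminus Y)\dd\lambda(S)=\iint f(Y,Z)\dd\lambda(Y)\dd\lambda(Z).
\end{equation}
Consequently, if $f$ vanishes on inadmissible configurations,
\begin{equation}\label{eq:corr}
 \E\sum_{S\subset\omega}f(S)=\int f(S)p(S)\dd\lambda(S),\qquad 1-c\eps|S|\le p(S)\le1.
\end{equation}
Here, $p(S)$ is the probability that $\omega$ has no particle within distance
$\eps$ of $S$. The lower bound follows from the upper bound for singletons.

\subsection{Main result}
Let $\T^d:=(\R/\Z)^d$, and denote by $(\cdot,\cdot)$ and $\|\cdot\|$ the inner
product and the norm of $L^2(\T^d\times\R^d;M\dd x\dd v)$. Let $\cK$ be the
space of functions
\[
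 \psi(x,v)=\rho(x)+u(x)\cdot v+\theta(x)\frac{|v|^2-d}2
\]
with $\rho$, $u$, and $\theta$ smooth on $\T^d$. The \emph{acoustic operator}
\[
 A\psi:=\Div u+\nabla(\rho+\theta)\cdot v+\frac2d\Div u\,\frac{|v|^2-d}2
\]
is skew-symmetric and generates a group of isometries of $\cK$ and of its
closure $\overline\cK$. The solution of \eqref{eq:acoustic} with datum
$g^0\in\overline\cK$ corresponds to $g(t):=e^{-tA}g^0$.

Set $\psi_L(x,v):=\psi(x/L,v)$. Given an amplitude $\delta>0$, the \emph{scaled
field} of mass, momentum, and energy at the macroscopic time $t$ is
\[
 \zeta_t(\psi):=\frac1{\delta N}\big(\la T_{Lt}\omega,\psi_L\ra-\E\la\omega,\psi_L\ra\big),
 \qquad\psi\in\cK.
\]
If $\omega$ has law $P$, we write $\E_P$ for the expectation, $P(t)$ for the law
of $T_{Lt}\omega$, and $\Ent(P|G):=\E_P\log(\dd P/\dd G)$, which is $+\infty$
unless $P\ll G$. Along a sequence of parameters and laws, we say that
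$\zeta_t\to g$ if $\E_P|\zeta_t(\psi)-(g,\psi)|\to0$ for all $\psi\in\cK$. For
$g\in\cK$ and $\delta$ small, the \emph{local Gibbs measure} $G^g$ is the
probability measure proportional to $e^{\delta\la\omega,g_L\ra}G$. All these
objects depend on the index $k$ below, which we mostly leave out.

\begin{theorem}[Acoustic limit]\label{thm:main}
Let $d\ge3$, and let $\eps_k\to0$ and $L_k\to\infty$ be arbitrary sequences.

\smallskip\noindent\underline{\emph{Equilibrium fluctuations:}}
If $\delta_k=N_k^{-1/2}$, then for all $t\ge0$ and $\psi\in\cK$
\begin{equation}\label{eq:main1}
 \E\big|\zeta_t(\psi)-\zeta_0(e^{tA}\psi)\big|^2\to0.
\end{equation}

\noindent\underline{\emph{Convergence of solutions:}}
Let the amplitudes $\delta_k$ and the initial laws $P_k$ satisfy
\begin{gather}
 \delta_k^2N_k\ge1,\qquad\delta_kL_k\to0,\qquad\delta_k\le\eps_k^{d+2},\label{eq:regime}\\
 \Ent(P_k|G_k)\le c\,\delta_k^2N_k.\label{eq:entbound}
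\end{gather}
Then, for all $t\ge0$ and $\psi\in\cK$,
\begin{equation}\label{eq:main2}
 \E_{P_k}\big|\zeta_t(\psi)-\zeta_0(e^{tA}\psi)\big|\to0.
\end{equation}
In particular, if $\zeta_0\to g^0\in\overline\cK$, then $\zeta_t\to g(t)$ for
all $t\ge0$, where $g$ solves the acoustic system \eqref{eq:acoustic} with datum
$g^0$.

\smallskip\noindent\underline{\emph{Entropy convergence:}}
Assume in addition that $\zeta_0\to g^0\in\cK$ and
$(\delta_k^2N_k)^{-1}\Ent(P_k|G_k)\to\frac12\|g^0\|^2$. Then, for all $t\ge0$,
\[
 (\delta_k^2N_k)^{-1}\Ent\big(P_k(t)\,\big|\,G_k^{g(t)}\big)\to0.
\]
\end{theorem}

For the proof, we cut the microscopic time interval $[0,Lt]$ into pieces, each
made of $K$ steps of the order of a mean free time. The defect in the balance
laws \eqref{eq:acoustic} is an average of the defects of the pieces. By the
invariance of $G$, one estimate serves for all pieces. We establish it in the
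limit $k\to\infty$ for fixed $K$, in Lemmas~\ref{lem:BG} and~\ref{lem:BGent},
and let $K\to\infty$ at the end.

\begin{remark}[Order of the limits]
As the sequences are arbitrary, a diagonal argument turns \eqref{eq:main1} into
\[
 \lim_{\eps\to0}\,\limsup_{L\to\infty}\,\E\big|\zeta_t(\psi)-\zeta_0(e^{tA}\psi)\big|^2=0.
\]
The same applies to \eqref{eq:main2}. With this order of limits the last
condition in \eqref{eq:regime} is automatic, and all amplitudes
$L^{-d/2}\ll\delta\ll L^{-1}$ are allowed.
\end{remark}

\begin{remark}[Examples]
For $\psi=\sqrt2\cos(2\pi\xi\cdot x)$ with $\xi\in\Z^d\setminus\{0\}$,
relation \eqref{eq:main1} and Lemma~\ref{lem:gibbs}(ii) below give the density
autocorrelation
\[
 \E[\zeta_0(\psi)\zeta_t(\psi)]\to\frac2{d+2}+\frac d{d+2}
 \cos\Big(2\pi|\xi|\sqrt{\tfrac{d+2}d}\,t\Big),
\]
with one heat mode and two sound modes. Out of equilibrium, $P_k=G_k^{g^0}$
fulfills all hypotheses on the initial laws if $\delta_k^2N_k\to\infty$, see
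Section~\ref{subsec:known}.
\end{remark}

\begin{remark}[Scope]
The theorem does not settle the conjecture of \cite{Spohn} at fixed $\eps$,
where the coefficients of \eqref{eq:acoustic} are expected to carry corrections
of order $\eps$, and it provides no rate. It covers neither the nonlinear nor
the viscous equations reached in \cite{BGSShydro,DHM2} near the Boltzmann--Grad
scaling. We do not claim that \eqref{eq:regime} is optimal.
\end{remark}

\section{Equilibrium fluctuations}\label{sec:fluct}

Here we establish \eqref{eq:main1}. After recalling some known facts in
Section~\ref{subsec:known}, we estimate clusters of collisions in
Section~\ref{subsec:clusters} and build the uniform approximation in
Section~\ref{subsec:approx}. The limits of time correlations and of the currents
are identified in Sections~\ref{subsec:cov} and~\ref{subsec:currents}, and the
argument is completed in Section~\ref{subsec:proof1}.

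\subsection{Known results and static estimates}\label{subsec:known}
The linearized collision operator
\[
 \cL j(v):=\int_{\R^d}\int_{\mathbb S^{d-1}}((v-v_*)\cdot\sigma)_+
 \big(j(v)+j(v_*)-j(v')-j(v_*')\big)M(v_*)\dd\sigma\dd v_*
\]
is self-adjoint and nonnegative in $L^2(M\dd v)$, and its null space is spanned
by $1,v_1,\dots,v_d,|v|^2$, see \cite{CIP}. By the spectral theorem,
\begin{equation}\label{eq:decay}
 0\le(j,e^{-t\cL}j)\to0\quad\text{as }t\to\infty,\qquad\text{for all }j\perp\ker\cL.
\end{equation}
We use two results on the dynamics.

\begin{theorem}[{\cite[Theorem 1.1]{BGSScorr}, \cite[Theorem 2.1]{BGSShydro}}]\label{thm:BGSS}
Let $d\ge3$, let $L\ge1$ and $t\ge0$ be fixed, and let $j=j(v)$ be bounded and
Lipschitz. Then
\[
 \lim_{\eps\to0}N^{-1}\Cov\big(\la\omega,j\ra,\la T_t\omega,j\ra\big)=(j,e^{-t\cL}j).
\]
\end{theorem}

In \cite{BGSShydro} the result is formulated on the unit torus with mean free
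path $\alpha$. The version above follows by dividing lengths and times by
$L=1/\alpha$.

\begin{theorem}[\cite{BFK}]\label{thm:BFK}
The number of collisions among $q$ identical hard spheres in $\R^d$ is bounded
by a constant which depends neither on the initial data nor on the diameter.
\end{theorem}

Set $\nabla_zF(\omega):=F(\omega\cup\{z\})-F(\omega)$ if $\omega\cup\{z\}$ is
admissible, and $\nabla_zF(\omega):=0$ otherwise. The next estimates are of a
classical kind, see \cite{BCC,Wu} for (i). They are proved in the Appendix.

\begin{lemma}[Static estimates]\label{lem:gibbs}
Let $\nu':=e^g\nu$ with $|g|\le(1+|v|^2)/4$, and let primes refer to the Gibbs
measure built on $\nu'$. For $\eps$ small, depending on $d$ only, the following
holds.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\Var'(F)\le2\int\E'|\nabla_zF|^2\dd\nu'(z)$ for all square-integrable $F$.
\item If $|f_1|,|f_2|\le1+|v|^2$, then
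$|\Cov'(\la\omega,f_1\ra,\la\omega,f_2\ra)-\int f_1f_2\dd\nu'|\le c\eps N$.
\item Let $U\subset U'$ be cubes with $\dist(U,\Lambda\setminus U')\ge\ell$.
Under $G$, conditioning on the configuration outside $U'$ changes the law of the
configuration in $U$ by at most $cNe^{-\ell/\eps}$ in total variation.
\end{enumerate}
\end{lemma}

The second derivative of a logarithmic moment generating function is a variance
under the tilted measure. Hence (ii) implies, for $\psi\in\cK$ and
$\eps,\delta\to0$,
\begin{equation}\label{eq:laplace}
 \log\E\,e^{\delta^2N\zeta_0(\psi)}=\delta^2N\big(\tfrac12\|\psi\|^2+o(1)\big).
\end{equation}
Likewise, under $G^{g^0}$ the variable $\zeta_0(\psi)$ has mean
$(g^0,\psi)+o(1)$ and variance $O(1/(\delta^2N))$. Together with
\eqref{eq:laplace}, this shows
$\Ent(G^{g^0}|G)=\delta^2N(\frac12\|g^0\|^2+o(1))$.

\subsection{Clusters of collisions}\label{subsec:clusters}
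We work on a time interval $[0,\tau]$ with $\tau\le1$, and measure
configurations by the conserved \emph{weight}
\[
 a(S):=\sum_{(x,v)\in S}\Big(2+\frac{|v|^2}{20}\Big).
\]
Note that $2^{|S|}\le e^{a(S)/2}$. The \emph{clusters} of $\omega$ are the
connected components of the graph which joins two particles if they collide
during $[0,\tau]$. Each cluster moves as if it were alone.

We will compare the evolutions with and without a given particle, and for this
reason we allow one particle $y$ to be \emph{marked}. The \emph{paths} of an
admissible configuration $S$ are the trajectories on $[0,\tau]$ of its particles
in the evolution of $S$ and, if $y\in S$, also in that of $S\setminus\{y\}$.
Paths of two distinct particles are in \emph{contact} if they are at distance at
most $\eps$ at some common time.

Let $Y\ne\emptyset$ be admissible, and let $C$ range over the configurations
without marked particle for which $Y\cup C$ is an admissible disjoint union. We
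write $C\in\cA(Y)$ if every particle of $C$ is linked to $Y$ by a chain of
contacts among the paths of $Y\cup C$. We write $C\in\cB(Y)$ if the same is true
for the paths of $Y$ and the paths of $C$, computed separately. Both classes
contain the empty set.

\begin{lemma}[Tree estimate]\label{lem:tree}
There is $\tau_0\in(0,1]$, depending on $d$ only, such that for $\tau\le\tau_0$
\[
 \int_{\cA(Y)\setminus\{\emptyset\}}e^{8a(C)}\dd\lambda(C)\le\tfrac12e^{a(Y)/4},
 \qquad\text{and hence}\qquad
 \int_{\cA(Y)}e^{8a(C)}\dd\lambda(C)\le2e^{a(Y)/4}.
\]
The same bounds hold for $\cB(Y)$, and for the backward flow.
\end{lemma}

\begin{proof}
Fix $q=|C|\ge1$ and the velocities in $C$. Put $\alpha:=a(Y\cup C)$ and
$\kappa:=c\eps^{d-1}\alpha^2$. We claim that the positions for which
$C\in\cA(Y)$ have Lebesgue measure at most $(\kappa\tau)^q/q!$.

More generally, split $Y\cup C$ into $r+1$ groups, the first of which contains
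$Y$. Freeze the positions in the first group and the relative positions inside
each of the other $r$ groups, which can then only be translated. Given
$s\in[0,\tau]$, consider the admissible translations for which no two groups are
in contact before time $s$, while the contacts in $[s,\tau]$ connect all groups.
We show by induction on $r$ that they have measure at most
$(\kappa(\tau-s))^r/r!$. The claim is the case $r=q$, $s=0$.

For $r=0$ there is nothing to prove. For $r\ge1$, let $t\in[s,\tau]$ be the
first time of contact between two groups. Up to that time each group moves as if
it were alone, so that its paths are translates of fixed curves. If the contact
involves the curves $x(\cdot)$ and $x_*(\cdot)$, the relative translation of the
two groups equals $x(t)-x_*(t)+\eps\sigma$ for some
$\sigma\in\mathbb S^{d-1}$. The Jacobian of this function of $(t,\sigma)$ is at
most $\eps^{d-1}|\dot x(t)-\dot x_*(t)|$. There are at most $\alpha$ curves, and
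by conservation of energy the sum of their speeds is at most $c\alpha$. The
Jacobians, summed over all pairs of curves and integrated in $\sigma$, are thus
bounded by $\kappa$. Once the relative translation is fixed, the two groups form
a single one, and the inductive hypothesis applies with $t$ in place of $s$. By
the area formula, the measure is at most
\[
 \int_s^\tau\kappa\,\frac{(\kappa(\tau-t))^{r-1}}{(r-1)!}\dd t=\frac{(\kappa(\tau-s))^r}{r!}.
\]

Since $\alpha^q/q!\le8^qe^{\alpha/8}$, the configurations with $|C|=q$
contribute at most
\[
 \int\frac{(c\tau\alpha^2)^q}{(q!)^2}e^{8a(C)}M^{\otimes q}\dd v_1\cdots\dd v_q
 \le e^{a(Y)/4}\Big(64c\tau\int e^{9(2+|v|^2/20)}M\dd v\Big)^q.
\]
The last integral is finite, and we sum over $q\ge1$ for $\tau$ small. For
$\cB(Y)$ the proof is identical, except that the two parts of a group which lie
in $Y$ and in $C$ evolve separately. The backward flow is obtained by reversing
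the velocities.
\end{proof}

From now on $\tau\le\tau_0$. The \emph{M\"obius transform} of a function $F$ of
configurations is
$\widehat F(S):=\sum_{S'\subset S}(-1)^{|S\setminus S'|}F(S')$. It is the unique
function with $F(\omega)=\sum_{S\subset\omega}\widehat F(S)$. For $Y\cup\omega$
admissible, let $I_Y(\omega)$ equal $1$ if no path of $\omega$ is in contact
with a path of $Y$, and $0$ otherwise. As before, $\omega$ contains no marked
particle. We set $\widehat I_Y(Z):=0$ if $Y\cup Z$ is not admissible.

\begin{lemma}[Absence of contacts]\label{lem:nocontact}
We have $\int|\widehat I_Y(Z)|e^{4a(Z)}\dd\lambda(Z)\le2e^{a(Y)/4}$.
\end{lemma}

\begin{proof}
Write $I_Y(\omega)$ as the product of
$1-\one_{\{C\text{ is in contact with }Y\}}$ over the clusters $C$ of $\omega$,
and expand. A subset $B\subset\omega$ is a union of clusters if and only if
$I_B(\omega\setminus B)=1$. With $\#B$ denoting the number of clusters of $B$,
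we get
\[
 I_Y(\omega)=1+\sum_{\emptyset\ne B\subset\omega}(-1)^{\#B}\one_{\cB(Y)}(B)\,I_B(\omega\setminus B).
\]
Therefore, $\widehat I_Y(\emptyset)=1$ and
$|\widehat I_Y(Z)|\le\sum_{\emptyset\ne B\subset Z}\one_{\cB(Y)}(B)|\widehat I_B(Z\setminus B)|$
for $Z\ne\emptyset$. Let $m_q(Y)$ be the integral in the statement, restricted
to $|Z|\le q$. Then $m_0=1$ and, by \eqref{eq:sumint},
\[
 m_q(Y)\le1+\int_{\cB(Y)\setminus\{\emptyset\}}e^{4a(B)}m_{q-1}(B)\dd\lambda(B).
\]
Induction and Lemma~\ref{lem:tree} give $m_q(Y)\le1+e^{a(Y)/4}\le2e^{a(Y)/4}$
for all $q$.
\end{proof}

\subsection{Approximation by local observables}\label{subsec:approx}
A \emph{kernel} is a function $\Phi$ of configurations which vanishes on the
empty set and on inadmissible sets. It has \emph{size} $n$ if $\Phi(S)=0$
whenever $a(S)>n$. We define
\[
 F_\Phi(\omega):=\sum_{S\subset\omega}\Phi(S),\qquad
 [\Phi]:=\esssup_{Y\ne\emptyset}\int|\Phi(Y\cup Z)|\dd\lambda(Z).
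\]
Each particle of $Z$ carries the large factor $\eps^{1-d}$. A uniform bound on
$[\Phi]$ thus expresses that the particles of $S$ are tied to each other as
tightly as by collisions. The next lemma shows that this property survives the
evolution.

\begin{lemma}[One time step]\label{lem:step}
Let $\Phi$ be a kernel of size $n$, let $\Psi$ be the M\"obius transform of
$F_\Phi\circ T_\tau$, extended by zero to inadmissible sets, and put
$\beta:=16e^{6n}[\Phi]$. Then
\begin{equation}\label{eq:pinned}
 \int|\Psi(Y\cup Z)|e^{4a(Z)}\dd\lambda(Z)\le\beta e^{2a(Y)}\qquad\text{for }Y\ne\emptyset.
\end{equation}
For every $n'$, the kernel $\Phi':=\one_{\{a\le n'\}}\Psi$ satisfies
\begin{equation}\label{eq:trunc}
 [\Phi']\le\beta e^{2n'},\qquad\Var\big(F_\Phi\circ T_\tau-F_{\Phi'}\big)\le c\beta^2e^{-n'}N,
\end{equation}
where $c$ depends on $d$ only.
\end{lemma}

\begin{proof}
\emph{Step 1: Representation of $\Psi$.} Mark a particle $y\in Y$. For
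$y\in X\subset Y$ and $Y\cup\omega$ admissible, let
\[
 \Xi_X(\omega):=F_\Phi\big(T_\tau(X\cup\omega)\big)-F_\Phi\big(T_\tau((X\setminus\{y\})\cup\omega)\big).
\]
By the definition of the M\"obius transform,
\begin{equation}\label{eq:PsiXi}
 \Psi(Y\cup Z)=\sum_{y\in X\subset Y}(-1)^{|Y\setminus X|}\,\widehat\Xi_X(Z).
\end{equation}
Let $C\subset\omega$ consist of the particles linked to $X$ by contacts among
the paths of $X\cup\omega$. It is the only subset of $\omega$ with $C\in\cA(X)$
and $I_{X\cup C}(\omega\setminus C)=1$. In both evolutions, $\omega\setminus C$
moves as if it were alone. Set $X^+:=T_\tau(X\cup C)$ and
$X^-:=T_\tau((X\setminus\{y\})\cup C)$. The subsets of
$T_\tau(\omega\setminus C)$ cancel in the difference, and we are left with
\[
 \Xi_X(\omega)=\sum_\pm\pm\sum_{\emptyset\ne S\subset X^\pm}\
 \sum_{S'\subset T_\tau(\omega\setminus C)}\Phi(S\cup S').
\]
For each $S'$, let $D$ be the union of the clusters of $\omega\setminus C$ which
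meet $S'$ at time $\tau$. Sorting the terms according to $C$ and $D$ gives
\[
 \Xi_X(\omega)=\sum_{C,D\subset\omega\text{ disjoint}}\Theta(C,D)\,
 I_{X\cup C\cup D}\big(\omega\setminus(C\cup D)\big),
\]
where
\[
 \Theta(C,D):=\one_{\cA(X)}(C)\,I_{X\cup C}(D)\sum_\pm\pm
 \sum_{\emptyset\ne S\subset X^\pm}\ \sum_{S'}\Phi(S\cup S'),
\]
and $S'$ now runs over those subsets of $T_\tau D$ which meet every cluster of
$D$ at time $\tau$. The transform $\widehat\Xi_X$ is given by the same formula
with $\widehat I_{X\cup C\cup D}$ in place of $I_{X\cup C\cup D}$. From
\eqref{eq:sumint} and Lemma~\ref{lem:nocontact} we infer
\begin{equation}\label{eq:Xi}
 \int|\widehat\Xi_X(Z)|e^{4a(Z)}\dd\lambda(Z)
 \le2e^{a(X)/4}\iint|\Theta(C,D)|e^{5a(C)+5a(D)}\dd\lambda(D)\dd\lambda(C),
\end{equation}
all integrals being restricted to admissible unions with $Y$.

\emph{Step 2: Proof of \eqref{eq:pinned}.} Fix $C$ and $S$, bound
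$I_{X\cup C}(D)$ by one, and let $D$ range over all admissible configurations.
The change of variables $D\mapsto T_\tau D=S'\cup D'$ preserves $\lambda$ and
$a$. The condition on $S'$ means that $D'\in\cA(S')$ for the backward flow, or
that $S'=D'=\emptyset$. By Lemma~\ref{lem:tree}, the term of index $S$
contributes to the integral in $D$ at most
\[
 \int|\Phi(S\cup S')|\,e^{5a(S')}\,2e^{a(S')/4}\dd\lambda(S')\le2e^{6n}[\Phi].
\]
Here we used that $S\ne\emptyset$. There are at most $2e^{(a(X)+a(C))/2}$
choices for the sign and for $S$. Applying Lemma~\ref{lem:tree} also to $C$, we
bound \eqref{eq:Xi} by
\[
 8e^{6n}[\Phi]\,e^{3a(X)/4}\int_{\cA(X)}e^{6a(C)}\dd\lambda(C)\le\beta e^{a(X)}.
\]
The sum in \eqref{eq:PsiXi} has at most $e^{a(Y)/2}$ terms, and
\eqref{eq:pinned} follows.

\emph{Step 3: Proof of \eqref{eq:trunc}.} The bound on $[\Phi']$ is immediate
from \eqref{eq:pinned}. Let $\Upsilon:=\one_{\{a>n'\}}|\Psi|$. By
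Lemma~\ref{lem:gibbs}(i), the variance is at most
\[
 2\int\E\Big(\sum_{S\subset\omega}\Upsilon(S\cup\{z\})\Big)^2\dd\nu(z)
 \le2\int|Y|\Big(\int\Upsilon(Y\cup Z)\dd\lambda(Z)\Big)^2\dd\lambda(Y).
\]
To get this inequality, we expanded the square as a sum over pairs $S_1,S_2$,
put $Y=(S_1\cap S_2)\cup\{z\}$, and used \eqref{eq:sumint}--\eqref{eq:corr}. We
estimate one factor of the square by \eqref{eq:pinned} and merge $Y$ and $Z$ in
the other. This leads to the upper bound
\begin{align*}
 2\beta\int|S|\,2^{|S|}e^{2a(S)}\Upsilon(S)\dd\lambda(S)
 &\le2\beta e^{-n'}\int|S|\,e^{4a(S)}|\Psi(S)|\dd\lambda(S)\\
 &\le2\beta^2e^{-n'}\int e^{6a(\{z\})}\dd\nu(z)\le c\beta^2e^{-n'}N,
\end{align*}
where the second line is \eqref{eq:pinned} for $Y=\{z\}$.
\end{proof}

The length $\tau_0$ of the step does not depend on the size of the kernel. We
can therefore iterate and reach any time.

\begin{lemma}[Approximation, uniformly in the volume]\label{lem:approx}
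Given $t,V,\eta>0$, there is $R\ge1$, independent of $\eps$ and $L$, with the
following property. To each bounded $h$ supported in $\{|v|\le V\}$ one can
associate linearly a kernel $\Phi^h$ of size $R$ such that
\[
 [\Phi^h]\le R\|h\|_\infty,\qquad
 \Var\big(\la T_t\omega,h\ra-F_{\Phi^h}(\omega)\big)\le\eta^2\|h\|_\infty^2N.
\]
The value $\Phi^h(S)$ is zero if the positions in $S$ have diameter larger than
$R$, and it depends only on the values of $h$ within distance $R$ of $S$. The
rule $h\mapsto\Phi^h$ commutes with translations and, in local coordinates, it
is the same for all $L\ge10R$.
\end{lemma}

\begin{proof}
Write $t=m\tau$ with $\tau\le\tau_0$. Let $\Phi_0$ equal $h$ on singletons and
vanish otherwise. It has size $n_0:=2+V^2/20$, and $[\Phi_0]\le\|h\|_\infty$.
Define recursively
\begin{equation}\label{eq:recursion}
 \Phi_{i+1}(S):=\one_{\{a(S)\le n_{i+1}\}}\sum_{S'\subset S}(-1)^{|S\setminus S'|}F_{\Phi_i}(T_\tau S').
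\end{equation}
By Lemma~\ref{lem:step}, we can choose $n_1,\dots,n_m$ one after the other,
independently of $\eps$, $L$, and $h$, so that
$F_{\Phi_i}\circ T_\tau-F_{\Phi_{i+1}}$ has standard deviation at most
$(\eta/m)\|h\|_\infty\sqrt N$. The same lemma bounds $[\Phi_m]/\|h\|_\infty$.
Set $\Phi^h:=\Phi_m$. The variance estimate follows from the invariance of $G$
and
\[
 F_{\Phi_0}\circ T_t-F_{\Phi_m}=\sum_{i=0}^{m-1}
 \big(F_{\Phi_i}\circ T_\tau-F_{\Phi_{i+1}}\big)\circ T_{(m-1-i)\tau}.
\]

All speeds occurring in \eqref{eq:recursion} are at most $\sqrt{20n_{i+1}}$.
Suppose that $\Phi_i$ vanishes on sets of diameter larger than $R_i$, and put
$r_i:=R_i+1+2\sqrt{20n_{i+1}}$. If $a(S)\le n_{i+1}$ and $S$ has diameter larger
than $R_{i+1}:=n_{i+1}r_i$, then $S$ splits into two nonempty parts $S_1,S_2$ at
distance larger than $r_i$. In this case $F_{\Phi_i}(T_\tau S')$ is the sum of a
function of $S'\cap S_1$ and a function of $S'\cap S_2$, whence
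$\Phi_{i+1}(S)=0$. The whole construction thus takes place in a ball of bounded
radius, where the dynamics on a large torus agrees with that on $\R^d$. It
remains to take $R$ large.
\end{proof}

\subsection{Limit of time correlations}\label{subsec:cov}
For the rest of the paper, limits are taken along the sequences $\eps_k\to0$ and
$L_k\to\infty$ of Theorem~\ref{thm:main}.

\begin{lemma}[Correlations in large volumes]\label{lem:cov}
Let $j\in L^2(M\dd v)$ with $\int jM\dd v=0$, and let
$\varphi=\varphi_k\colon\Lambda\to[-1,1]$ satisfy $\Lip\varphi_k\to0$. Then, for
every $t\ge0$,
\[
 \frac1N\Cov\big(\la\omega,\varphi j\ra,\la T_t\omega,\varphi j\ra\big)
 -(j,e^{-t\cL}j)\,\frac1{L^d}\int_\Lambda\varphi^2\dd x\to0.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:gibbs}(i) gives $\Var\la\omega,\varphi j\ra\le2\|j\|^2N$. By
density, we may assume that $j$ is Lipschitz and supported in some ball
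$\{|v|\le V\}$, with $|j|\le1$ and mean zero. Fix $\eta>0$ and apply
Lemma~\ref{lem:approx} to $h=\varphi j$ (for $t=0$, take $\Phi^h=\Phi_0$). Let
\[
 \mathsf Ph(z):=\int\Phi^h(\{z\}\cup Z)\dd\lambda(Z),\qquad\text{so that}\quad
 \|\mathsf Ph\|_\infty\le R\|h\|_\infty.
\]
Under $G$, the velocities are independent with law $M$, given the positions. As
$j$ has mean zero, particles outside $S$ are uncorrelated with $\Phi^h(S)$, and
\eqref{eq:corr} yields
\[
 \Cov\big(\la\omega,h\ra,F_{\Phi^h}\big)=\E\sum_{S\subset\omega}\la S,h\ra\Phi^h(S)
 =\int h\,\mathsf Ph\dd\nu+O(R^2\eps N).
\]
Applying linearity and locality to $(\varphi-\varphi(x_0))j$ in a neighborhood
of $x_0$, we find $|\mathsf P(\varphi j)-\varphi\,\mathsf Pj|\le cR^2\Lip\varphi$.
Moreover, $\mathsf Pj$ is a function of $v$ alone, and it is the same for all
$L\ge10R$. With $p_\eps:=\int j\,\mathsf Pj\,M\dd v$, we conclude that
\begin{equation}\label{eq:compare}
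 \Big|\frac1N\Cov\big(\la\omega,\varphi j\ra,\la T_t\omega,\varphi j\ra\big)
 -\frac{p_\eps}{L^d}\int_\Lambda\varphi^2\dd x\Big|\le2\eta+cR^2(\eps+\Lip\varphi)
\end{equation}
for every $L\ge10R$, where the number $p_\eps$ does not depend on $L$.

We use \eqref{eq:compare} twice. On the fixed torus $L=10R$ with $\varphi=1$, it
combines with Theorem~\ref{thm:BGSS} to give
$\limsup_{\eps\to0}|p_\eps-(j,e^{-t\cL}j)|\le2\eta$. For $L=L_k$ and
$\varphi=\varphi_k$, it then shows that the quantity in the statement is
asymptotically at most $4\eta$ in absolute value. Finally, let $\eta\to0$.
\end{proof}

\subsection{Limit of the currents}\label{subsec:currents}
Fix $\psi\in\cK$, on which constants may now depend. The contribution of a
cluster $C$ to the defect in the balance laws during one step is
\[
 w(C):=L\big(\la T_\tau C,\psi_L\ra-\la C,\psi_L\ra\big)-\int_0^\tau\la T_sC,(A\psi)_L\ra\dd s.
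\]
The paths of $C$ have total length at most $10a(C)$, so that their union has
diameter at most $11a(C)$. If $x_0$ is a point of this union, the quantity
$\la T_sC,\psi_L(x_0,\cdot)\ra$ does not depend on $s$. Subtracting it, we obtain
\begin{equation}\label{eq:wbound}
 |w(C)|\le c\,a(C)\min\{a(C),L\}.
\end{equation}
In Section~\ref{sec:noneq} we will need a localized version of the defect. Given
$\chi\colon\Lambda\to[-1,1]$, let $\bar\chi(C)$ be the mean of $\chi$ over the
initial positions in $C$. For an integer $K\ge1$, define
\[
 W^\chi(\omega):=\sum_{C\text{ cluster of }\omega}\bar\chi(C)w(C),\qquad
 W_K^\chi:=\frac1K\sum_{i=0}^{K-1}W^\chi\circ T_{i\tau}.
\]

\begin{lemma}[Boltzmann--Gibbs principle]\label{lem:BG}
There are numbers $\gamma_K>0$, depending on $\psi$ only, with $\gamma_K\to0$ as
$K\to\infty$, such that
\[
 \limsup_{k\to\infty}N^{-1}\Var\big(W_K^\chi\big)\le\gamma_K
\]
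for all sequences $\tau=\tau_k\in(0,\tau_0]$ and $\chi=\chi_k$ with
$|\chi_k|\le1$ and $\Lip\chi_k\to0$.
\end{lemma}

\begin{proof}
The kinetic current which is not accounted for by $A$ is
\[
 J:=v\cdot\nabla_x\psi-A\psi=\Big(v\otimes v-\frac{|v|^2}d\mathrm{Id}\Big):\nabla u
 +\frac{|v|^2-d-2}2\,v\cdot\nabla\theta.
\]
We first check that
$\cR(\omega):=W^\chi(\omega)-\int_0^\tau\la T_s\omega,\chi J_L\ra\dd s$
satisfies
\begin{equation}\label{eq:transfer}
 N^{-1}\Var\cR\to0.
\end{equation}
We have $\cR(\omega)=\sum_C\cR(C)$, the sum being over the clusters, and
$|\cR(C)|\le c\,a(C)^2$ by \eqref{eq:wbound}. Differentiating
$L\la T_sC,\psi_L\ra$ between collisions, we see that $w(C)$ equals
$\int_0^\tau\la T_sC,J_L\ra\dd s$ plus the sum of the jumps of this function. A
jump would vanish if the two colliding particles had the same position, and it
is thus at most $c\eps a(C)$. Fix $n$, and let $a(C)\le n$. For $k$ large, $C$
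moves as in $\R^d$, and Theorem~\ref{thm:BFK} bounds the number of jumps.
Moreover, $|\chi-\bar\chi(C)|\le11n\Lip\chi$ along the paths of $C$. Hence
\[
 |\cR(C)|\le c_n(\eps+\Lip\chi)\qquad\text{if }a(C)\le n.
\]
Now add a marked particle $z$ to $\omega$, and let $D\subset\omega$ be the set
of particles linked to $z$ by contacts. Then $D\in\cA(\{z\})$, and the clusters
outside $D\cup\{z\}$ are unchanged. By \eqref{eq:corr} and
Lemma~\ref{lem:tree},
\begin{align*}
 \E|\nabla_z\cR|^2&\le c_n(\eps+\Lip\chi)^2
 +c\int_{\cA(\{z\})}\big(a^4\one_{\{a>n\}}\big)(D\cup\{z\})\dd\lambda(D)\\
 &\le c_n(\eps+\Lip\chi)^2+ce^{-n}e^{3a(\{z\})}.
\end{align*}
We apply Lemma~\ref{lem:gibbs}(i) and let first $k$ and then $n$ tend to
infinity. This proves \eqref{eq:transfer}.

By the invariance of $G$, it remains to consider
$K^{-1}\int_0^{K\tau}\la T_s\omega,\chi J_L\ra\dd s$. The function $J$ is a
finite sum of products $\phi(x)j(v)$, where $\phi$ is smooth, $|\phi|\le1$, and
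$j$ is a polynomial orthogonal to $\ker\cL$. For one such product, put
$\varphi:=\chi\phi(\cdot/L)$. The corresponding variance, divided by $N$, is at
most
\[
 \frac1{K^2}\int_0^{K\tau_0}\!\!\int_0^{K\tau_0}\frac1N
 \big|\Cov\big(\la\omega,\varphi j\ra,\la T_{|s-s'|}\omega,\varphi j\ra\big)\big|\dd s\dd s'.
\]
The integrand is bounded by $2\|j\|^2$. By Lemma~\ref{lem:cov} and Fatou's
Lemma, the upper limit as $k\to\infty$ does not exceed
$2\tau_0K^{-1}\int_0^{K\tau_0}(j,e^{-s\cL}j)\dd s$. In view of
\eqref{eq:decay}, this tends to zero as $K\to\infty$.
\end{proof}

\subsection{Proof of the first part of Theorem~\ref{thm:main}}\label{subsec:proof1}
Let $\delta=N^{-1/2}$, and let $\|\cdot\|_k$ be the norm of $L^2(G)$. By
Lemmas~\ref{lem:gibbs} and~\ref{lem:BG} and the invariance of $G$, for all
$\psi\in\cK$, all $K$, and all sequences $\tau\le\tau_0$ we have
\begin{subequations}\label{eq:two}
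\begin{align}
 &\limsup_{k\to\infty}\,\sup_{s\ge0}\|\zeta_s(\psi)\|_k\le c\|\psi\|,\label{eq:twoa}\\
 &\limsup_{k\to\infty}\,\sup_{s\ge0}\frac1{\delta N}\big\|W_K^1\circ T_s-\E W_K^1\big\|_k
 \le c\sqrt{\gamma_K},\label{eq:twob}
\end{align}
\end{subequations}
with $c$ independent of $\psi$ and $K$. Only these two bounds are used in what
follows.

The defect in the weak form of \eqref{eq:acoustic} is
\[
 r_t(\psi):=\zeta_t(\psi)-\zeta_0(\psi)-\int_0^t\zeta_s(A\psi)\dd s.
\]
Given $t>0$ and $K$, let $m:=\lceil Lt/(K\tau_0)\rceil$ and $\tau:=Lt/(mK)$. The
definition of $w$ gives the exact identity
\[
 r_t(\psi)=\frac KL\sum_{l=0}^{m-1}\frac1{\delta N}\big(W_K^1\circ T_{lK\tau}-\E W_K^1\big).
\]
As $mK/L\to t/\tau_0$, the bound \eqref{eq:twob} shows that
$\limsup_k\|r_t(\psi)\|_k\le ct\sqrt{\gamma_K}$. Since $K$ is arbitrary,
\begin{equation}\label{eq:defect}
 \|r_t(\psi)\|_k\to0\qquad\text{for all }t\ge0\text{ and }\psi\in\cK.
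\end{equation}

Assume first that $\psi$ is a trigonometric polynomial in $x$. It then lies in a
finite-dimensional subspace of $\cK$ which is invariant under $A$. On this
subspace, Duhamel's formula reads
\[
 \zeta_t(\psi)-\zeta_0(e^{tA}\psi)=r_t(\psi)+\int_0^tr_s\big(Ae^{(t-s)A}\psi\big)\dd s.
\]
The norm of the right-hand side tends to zero by \eqref{eq:defect},
\eqref{eq:twoa}, and dominated convergence. A general $\psi\in\cK$ is
approximated by its Fourier sums. The errors are controlled by \eqref{eq:twoa},
because $e^{tA}$ is an isometry. \qed

\section{Convergence of solutions and entropy convergence}\label{sec:noneq}

We now assume \eqref{eq:regime}--\eqref{eq:entbound}, and our goal is
\eqref{eq:two} for the norm of $L^1(P)$. The a priori estimate is provided by
the entropy inequality and the invariance of $G$, namely,
\begin{equation}\label{eq:entineq}
 \E_P[F\circ T_s]\le c\delta^2N+\log\E\,e^F\qquad\text{for all }s\ge0.
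\end{equation}
The defect $W_K^1$ is too singular for a direct use of \eqref{eq:entineq}. In
Section~\ref{subsec:goodbad} we discard the bad clusters, and in
Section~\ref{subsec:local} we replace the remaining part by a sum of bounded
local terms. The exponential moments of this sum are governed by the variance in
Lemma~\ref{lem:BG}, as shown in Section~\ref{subsec:conclusion}.

Fix $\psi\in\cK$, an integer $K$, and a sequence $\tau\le\tau_0$. Put
$n:=\lceil(\log N)^2\rceil$. For $k$ large, \eqref{eq:regime} implies
$\delta^{-2}\le N\le\delta^{-d-1}$, $\eps^{-1}\le N$, and
$N^{1/2}\le L^d\le N$. As $\delta\eps^{-d-1}\le\delta^{1/(d+2)}$, we have
\begin{equation}\label{eq:room}
 \delta\,\eps^{-d-1}n^q\to0\quad\text{and}\quad n^q/L\to0\qquad\text{for every }q.
\end{equation}
A quantity is called \emph{negligible} if it is $O(N^{-q})$ for every $q$, as is
the case for $e^{-n}$.

\subsection{Good and bad clusters}\label{subsec:goodbad}
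A cluster $C$ is \emph{good} if $a(C)\le n$ and \emph{bad} otherwise. Let
$H(\omega)$ be the total weight of the bad clusters of $\omega$. A \emph{string}
is a sequence of $n$ distinct particles in which consecutive positions are at
distance at most $3\eps$. Let $H'(\omega)$ be the maximal number of disjoint
strings in $\omega$.

\begin{lemma}[A priori estimates]\label{lem:bad}
The quantities $\E e^H-1$ and $\E e^{H'}-1$ are negligible, and
\[
 \sup_{s\ge0}\E_P\big[(H+H')\circ T_s\big]\le c\delta^2N.
\]
\end{lemma}

\begin{proof}
Let $f(C):=e^{a(C)}$ if $C$, evolving alone, is a single bad cluster, and
$f(C):=0$ otherwise. Then $e^H$ is at most the sum of $f(C_1)\cdots f(C_q)$ over
all unordered families of $q\ge0$ disjoint subsets of $\omega$. By
\eqref{eq:sumint}--\eqref{eq:corr} and Lemma~\ref{lem:tree},
\[
 \log\E e^H\le\int f\dd\lambda
 \le e^{-n}\int\!\!\int_{\cA(\{z\})}e^{2a(C\cup\{z\})}\dd\lambda(C)\dd\nu(z)\le cNe^{-n}.
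\]
The set of strings has $\nu^{\otimes n}$-measure at most $N(c\eps)^{n-1}$. The
same argument thus gives $\log\E e^{H'}\le eN(c\eps)^{n-1}$. The last assertion
follows from \eqref{eq:entineq} and $\delta^2N\ge1$.
\end{proof}

Define $\widetilde W_K^\chi$ like $W_K^\chi$, but summing over good clusters
only. By \eqref{eq:wbound},
\[
 |W_K^\chi-\widetilde W_K^\chi|\le\frac{cL}K\sum_{i=0}^{K-1}H\circ T_{i\tau}.
\]
The difference is therefore negligible in $L^2(G)$, and
\begin{equation}\label{eq:badpart}
 \sup_{s\ge0}\E_P\big|(W_K^1-\widetilde W_K^1)\circ T_s\big|\le cL\delta^2N=o(\delta N).
\end{equation}
Here the assumption $\delta L\to0$ is essential, since a bad cluster might carry
its energy across the whole vessel in one step.

\subsection{Localization}\label{subsec:local}
By \eqref{eq:room}, we can choose $\ell\in[n^2,2n^2]$ such that $L/\ell$ is a
multiple of $8$. For $b\in\ell\Z^d/L\Z^d$, let $Q_r(b):=b+[-r\ell,r\ell]^d$. Let
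$(\chi_b)_b$ be the partition of unity given by products of tent functions, with
$\chi_b$ supported in $Q_1(b)$. We set
\[
 F_b:=\widetilde W_K^{\chi_b}-\E\widetilde W_K^{\chi_b},\qquad\text{so that}\quad
 \sum_bF_b=\widetilde W_K^1-\E\widetilde W_K^1.
\]
At most $c(\ell/\eps)^d$ spheres fit into $Q_1(b)$. Hence \eqref{eq:wbound}
gives
\begin{equation}\label{eq:B}
 |F_b|\le B:=c\,\eps^{-d}n^{2d+2}.
\end{equation}
The sum $\sum_b\Var F_b$ is the average of $\Var(\sum_b\pm F_b)$ over all
choices of the signs. Each function $\chi=\sum_b\pm\chi_b$ satisfies
$|\chi|\le1$ and $\Lip\chi\le c/\ell\to0$. Applying Lemma~\ref{lem:BG} to a
maximizing choice for each $k$, we get
\begin{equation}\label{eq:sumvar}
 \sum_b\Var F_b\le(\gamma_K+o(1))N.
\end{equation}

Let $V:=\sqrt{20n}$ and $\Delta:=\eps/V$. We call $b$ \emph{regular} for
$\omega$ if both of the following conditions hold:
\begin{enumerate}[(a)]
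\item for $0\le i<K$, no particle of a bad cluster of $T_{i\tau}\omega$ visits
$Q_2(b)$ during $[i\tau,(i+1)\tau]$;
\item for all integers $l$ with $0\le l\Delta\le K\tau$, the configuration
$T_{l\Delta}\omega$ has no string in $Q_2(b)$.
\end{enumerate}
The proof of the next lemma follows a classical idea from the construction of
infinite particle dynamics \cite{Alexander,Sinai}.

\begin{lemma}[Finite speed of propagation]\label{lem:speed}
Let $k$ be large. If $\omega$ and $\omega'$ coincide in $Q_2(b)$ and $b$ is
regular for both, then $F_b(\omega)=F_b(\omega')$.
\end{lemma}

\begin{proof}
By (a), all particles in $Q_2(b)$ have speed at most $V$ during $[0,K\tau]$.
Inside this cube they thus travel at most $\eps$ in time $\Delta$. Suppose that
the two evolutions coincide at time $l\Delta$ in a cube $U\subset Q_2(b)$ with
center $b$. Let $U'$ be obtained from $U$ by removing a boundary layer of width
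$3n\eps$. We claim that the evolutions coincide in $U'$ during
$[l\Delta,(l+1)\Delta]\cap[0,K\tau]$.

Consider a particle of the first system which visits $U'$ in this interval. At
time $l\Delta$ it is within $\eps$ of $U'$. Let $C$ be its connected component
at that time in the graph which joins particles at distance at most $3\eps$. A
self-avoiding walk through $n$ vertices which starts from our particle would be
a string in $U$, and this is excluded by (b). Hence $C$ lies within
$(3n-5)\eps$ of $U'$, and its $5\eps$-neighborhood lies in $U$. In particular,
$C$ is a connected component for the second system as well. By the bound on the
speeds, in neither system can a particle of $C$ meet a particle outside $C$
during the interval. So $C$ moves in the same way in both. Exchanging the two
systems, we obtain the claim.

The layers removed up to time $K\tau$ have total width at most
$3n\eps(K/\Delta+1)\le cKn^{3/2}\le\ell/2$. The evolutions therefore coincide in
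$Q_{3/2}(b)$ during $[0,K\tau]$. A cluster with $\bar\chi_b\ne0$ is good by (a),
so that it stays within distance $11n\le\ell/4$ of $Q_1(b)$. It is then a
cluster of both systems, with the same paths.
\end{proof}

Let $\mathcal F_b$ be the $\sigma$-algebra generated by the configuration in
$Q_2(b)$, and define
\[
 f_b:=\frac{\E[F_b\one_{\{b\text{ regular}\}}\,|\,\mathcal F_b]}
 {\E[\one_{\{b\text{ regular}\}}\,|\,\mathcal F_b]},
\]
with $0/0:=0$. Then $f_b$ is $\mathcal F_b$-measurable and $|f_b|\le B$. By
Lemma~\ref{lem:speed}, $f_b=F_b$ almost surely on the event that $b$ is regular.

Let $\cI(\omega)$ be the number of irregular $b$. The paths of a cluster $C$
meet at most $c\,a(C)$ of the cubes $Q_2(b)$, and these cubes have bounded
overlap. Consequently,
\[
 \cI\le c\sum_{0\le i<K}H\circ T_{i\tau}+c\sum_{0\le l\le K\tau/\Delta}H'\circ T_{l\Delta}.
\]
There are at most $cK\sqrt n/\eps$ terms. By Lemma~\ref{lem:bad}, $\E\,\cI$ is
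negligible. The same lemma, \eqref{eq:B}, and \eqref{eq:room} give
\begin{equation}\label{eq:locerror}
 \sup_{s\ge0}\E_P\sum_b|F_b-f_b|\circ T_s\le2B\cdot cK\frac{\sqrt n}\eps\,\delta^2N=o(\delta N).
\end{equation}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}\label{subsec:conclusion}

\begin{lemma}[Boltzmann--Gibbs principle under an entropy bound]\label{lem:BGent}
The estimates \eqref{eq:two} hold if $\|\cdot\|_k$ is the norm of $L^1(P)$.
\end{lemma}

\begin{proof}
For \eqref{eq:twoa}, we may assume $\|\psi\|=1$. We apply \eqref{eq:entineq} to
$F=\delta^2N|\zeta_0(\psi)|$ and use $e^{|x|}\le e^x+e^{-x}$,
\eqref{eq:laplace}, and $\delta^2N\ge1$.

As for \eqref{eq:twob}, by \eqref{eq:badpart} and \eqref{eq:locerror} we may
replace $W_K^1-\E W_K^1$ with $\sum_bf_b$. Split the points $b$ into $8^d$
classes modulo $8\ell\Z^d$, and let $\sum'$ denote the sum over one class. Put
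$\mu:=\pm\delta/\sqrt{\gamma_K}$. By \eqref{eq:room} and \eqref{eq:B}, we have
$|\mu|B\le1$ for $k$ large.

The cubes $Q_3(b)$ of the class are at mutual distance at least $2\ell>\eps$.
Given the configuration outside their union, the configurations inside them are
thus independent. By Lemma~\ref{lem:gibbs}(iii), the conditional expectation of
$e^{\mu f_b}$ differs from $\E e^{\mu f_b}$ by a negligible amount. The latter
differs from $\E e^{\mu F_b}$ by at most $e\,\E\,\cI$, which is negligible as
well. Since $\E F_b=0$ and $e^x\le1+x+x^2$ for $|x|\le1$, the conditional
expectation is at most $1+\mu^2\Var F_b+N^{-2}$. There are at most $N$ points
$b$. Multiplying and using \eqref{eq:sumvar}, we obtain
\[
 \log\E\exp\Big(\mu\sum\nolimits'f_b\Big)\le\mu^2\sum_b\Var F_b+N^{-1}\le2\delta^2N
\]
for both signs and $k$ large. Now \eqref{eq:entineq} yields
\[
 \sup_{s\ge0}\E_P\Big|\sum\nolimits'f_b\circ T_s\Big|
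 \le\frac{c\delta^2N+\log2}{|\mu|}\le c\sqrt{\gamma_K}\,\delta N,
\]
with $c$ independent of $K$. It remains to sum over the classes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first part was proved in Section~\ref{subsec:proof1}. Thanks to
Lemma~\ref{lem:BGent}, the argument given there applies to the norm of $L^1(P)$
and gives \eqref{eq:main2}. If $\zeta_0\to g^0$, then $\zeta_t(\psi)$ converges
to $(g^0,e^{tA}\psi)=(g(t),\psi)$, which is the convergence of solutions.

For the last part, note that $\Ent(P(t)|G)=\Ent(P|G)$, since the flow is
invertible and preserves $G$. By the definition of the local Gibbs measure,
\[
 \frac{\Ent(P(t)|G^{g(t)})}{\delta^2N}=\frac{\Ent(P|G)}{\delta^2N}-\E_P\,\zeta_t(g(t))
 +\frac{\log\E\,e^{\delta^2N\zeta_0(g(t))}}{\delta^2N}.
\]
By the assumption, the convergence of solutions, and \eqref{eq:laplace}, the
right-hand side tends to
$\frac12\|g^0\|^2-\|g(t)\|^2+\frac12\|g(t)\|^2$. This is zero, because the
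acoustic system conserves the energy $\frac12\|g\|^2$.
\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Lemma~\ref{lem:gibbs}]
Identity \eqref{eq:sumint}, written for $\nu'$, gives
\begin{equation}\label{eq:GNZ}
 \E'\sum_{z\in\omega}f(z,\omega\setminus\{z\})
 =\int\E'\big[\one_{\{\omega\cup\{z\}\text{ admissible}\}}f(z,\omega)\big]\dd\nu'(z).
\end{equation}
Note also that the particles with position in a given ball of radius $\eps$ form
a set of $\nu'$-measure at most $c\eps$.

(i) Consider the Markov process in which each particle dies at rate one, while
new particles are proposed with intensity $\nu'$ and are accepted if the outcome
is admissible. Its jump rates are bounded. By \eqref{eq:GNZ}, it is reversible
for the Gibbs measure, with Dirichlet form $\int\E'|\nabla_zF|^2\dd\nu'$. Run
two copies with the same proposals and with the same death times for common
particles. Call a particle a \emph{discrepancy} if it is present in one copy
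only. Discrepancies die at rate one, and a new one can only be born within
distance $\eps$ of an existing one. Their expected number thus decays at least
like $e^{-(1-c\eps)t}\le e^{-t/2}$. For bounded $F$, the semigroup $\mathsf S_t$
therefore satisfies
\[
 |\mathsf S_tF(\omega)-\mathsf S_tF(\omega')|\le2\|F\|_\infty(|\omega|+|\omega'|)e^{-t/2}.
\]
Hence $\Var'(\mathsf S_tF)=O(e^{-t})$, and the spectral measure of $F-\E'F$ for
minus the generator is supported in $[1/2,\infty)$. This proves (i) for bounded
$F$, and the general case follows by density.

(ii) Let $F:=\la\omega,f_2\ra$ and
$\Gamma(\omega):=\int f_1(z)\one_{\{\omega\cup\{z\}\text{ admissible}\}}\dd\nu'(z)$.
By \eqref{eq:GNZ},
\[
 \Cov'(\la\omega,f_1\ra,F)=\int f_1(z)\,\E'[\nabla_zF]\dd\nu'(z)+\Cov'(\Gamma,F).
\]
Here, $\E'[\nabla_zF]=(1+O(\eps))f_2(z)$. Moreover, $|\nabla_z\Gamma|\le c\eps$,
so that (i) bounds the last term by $c\eps N$.

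(iii) Given the configuration outside $U'$, the conditional law inside is
invariant for the process of (i) with births and deaths confined to $U'$. Couple
two such processes as above, with different exterior configurations, and start
each of them from its invariant law. Let $m(t)$ be the expected sum of
$e^{-\dist(x,U)/\eps}$ over the discrepancies in $U'$. A new discrepancy is born
within distance $\eps$ either of an existing one or of $\Lambda\setminus U'$.
Therefore,
\[
 \dot m\le-(1-c\eps)m+Ne^{1-\ell/\eps},
\]
and $\limsup_{t\to\infty}m(t)\le cNe^{-\ell/\eps}$. As $m(t)$ bounds the
probability that the two copies differ in $U$, the two conditional laws in $U$
are at distance at most $cNe^{-\ell/\eps}$ in total variation. Averaging over
one of the two exterior configurations gives the assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alexander} R.~K. Alexander, \emph{The infinite hard-sphere system},
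Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BGL} C.~Bardos, F.~Golse, C.~D. Levermore, The acoustic limit for the
Boltzmann equation, \emph{Arch. Ration. Mech. Anal.} 153 (2000), 177--204.

\bibitem{BLLS} H.~van Beijeren, O.~E. Lanford, J.~L. Lebowitz, H.~Spohn,
Equilibrium time correlation functions in the low-density limit, \emph{J. Stat.
Phys.} 22 (1980), 237--257.

\bibitem{BCC} L.~Bertini, N.~Cancrini, F.~Cesi, The spectral gap for a
Glauber-type dynamics in a continuous gas, \emph{Ann. Inst. H. Poincar\'e
Probab. Statist.} 38 (2002), 91--108.

\bibitem{BGS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, From hard sphere
dynamics to the Stokes--Fourier equations: an $L^2$ analysis of the
Boltzmann--Grad limit, \emph{Ann. PDE} 3 (2017), Paper No.~2.

\bibitem{BGSScluster} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella,
Cluster expansion for a dilute hard sphere gas dynamics, \emph{J. Math. Phys.}
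63 (2022), 073301.

\bibitem{BGSScorr} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella,
Long-time correlations for a hard-sphere gas at equilibrium, \emph{Comm. Pure
Appl. Math.} 76 (2023), 3852--3911.

\bibitem{BGSShydro} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond, S.~Simonella,
Dynamics of dilute gases at equilibrium: from the atomistic description to
fluctuating hydrodynamics, \emph{Ann. Henri Poincar\'e} 25 (2024), 213--234.

\bibitem{BW} C.~Boldrighini, W.~D. Wick, Fluctuations in a one-dimensional
mechanical system. I. The Euler limit, \emph{J. Stat. Phys.} 52 (1988),
1069--1095.

\bibitem{BR} T.~Brox, H.~Rost, Equilibrium fluctuations of stochastic particle
systems: the role of conserved quantities, \emph{Ann. Probab.} 12 (1984),
742--759.

\bibitem{BFK} D.~Burago, S.~Ferleger, A.~Kononenko, Uniform estimates on the
number of collisions in semi-dispersing billiards, \emph{Ann. of Math.} 147
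(1998), 695--708.

\bibitem{CIP} C.~Cercignani, R.~Illner, M.~Pulvirenti, \emph{The mathematical
theory of dilute gases}, Springer, New York, 1994.

\bibitem{DHM1} Y.~Deng, Z.~Hani, X.~Ma, Long time derivation of the Boltzmann
equation from hard sphere dynamics, arXiv:2408.07818.

\bibitem{DHM2} Y.~Deng, Z.~Hani, X.~Ma, Hilbert's sixth problem: derivation of
fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.

\bibitem{Doyon} B.~Doyon, Hydrodynamic projections and the emergence of
linearised Euler equations in one-dimensional isolated systems,
arXiv:2011.00611.

\bibitem{FO} P.~A. Ferrari, S.~Olla, Macroscopic diffusive fluctuations for
generalized hard rods dynamics, arXiv:2305.13037.

\bibitem{FSS} M.~Friedrich, M.~Seitz, U.~Stefanelli, Discrete-to-continuum
linearization in atomistic dynamics, arXiv preprint, 2023.

\bibitem{Lanford} O.~E. Lanford, Time evolution of large classical systems, in
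\emph{Dynamical systems, theory and applications}, Lecture Notes in Phys. 38,
Springer, Berlin, 1975, 1--111.

\bibitem{LeBihan} C.~Le Bihan, Long time validity of the linearized Boltzmann
equation for hard spheres: a proof without billiard theory, arXiv:2212.04392.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan, H.-T. Yau, Hydrodynamical limit for a
Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993),
523--560.

\bibitem{OX} S.~Olla, L.~Xu, Equilibrium fluctuation for an anharmonic chain
with boundary conditions in the Euler scaling limit, arXiv:1808.00306.

\bibitem{OAI} OpenAI, Hard-sphere fluctuations on the regular Boltzmann
lifespan, preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{PS} M.~Pulvirenti, S.~Simonella, Some considerations on the
fluid-dynamical limit of particle systems, arXiv:2609.18550.

\bibitem{Sinai} Ya.~G. Sinai, Construction of cluster dynamics for dynamical
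systems of statistical mechanics, \emph{Vestnik Moskov. Univ. Ser. I Mat. Meh.}
29 (1974), 152--158.

\bibitem{Spohn} H.~Spohn, \emph{Large scale dynamics of interacting particles},
Springer, Berlin, 1991.

\bibitem{Wu} L.~Wu, Estimate of spectral gap for continuous gas, \emph{Ann.
Inst. H. Poincar\'e Probab. Statist.} 40 (2004), 387--409.

\end{thebibliography}

\end{document}
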